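# Spherical varieties over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every quasi-projective complex spherical variety has a model over ℤ[1/2] whose geometric fibres are spherical with the same combinatorial invariants. Such a model exists over ℤ if and only if the variety has no spherical root of type N. Smooth varieties have smooth models, and wonderful varieties have wonderful models.

## 1. Introduction

Let G be a split reductive group over ℤ, with Borel subgroup B = TU and simple roots S. Flag varieties and toric varieties are defined over ℤ, with the same combinatorics in every characteristic. We determine when this holds for a spherical G-variety.

**Previous results.** For an arbitrary spherical variety, good models were known only outside an unspecified finite set of primes [Sa, Prop. 2.3.5], and Frobenius splitting only for p ≫ 0 [BI]. Small primes had been treated for special classes:

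- group compactifications, by Strickland [St];
- symmetric varieties with p ≠ 2, by De Concini–Springer [DS] and Bao–Song [BS];
- some further families, by Tange [Ta].

Knop and Röhrle [KR] found ℤ-forms of connected reductive spherical subgroups from the classification tables. They and Wedhorn [We] showed that sphericity persists in flat families of subgroups. The combinatorial invariants can nevertheless jump in such families. The question also arises in relative Langlands duality, where distinguished split integral forms are expected [BZSV, §§3.9, 5.3].

**New results.** Let X be a complex spherical variety with weight lattice Λ. Normalize its spherical roots to be primitive in Λ ∩ ℤS. A spherical root has *type N* if it is not primitive in ℤS. Put ℤ_X = ℤ[1/2] if X has such a root, and ℤ_X = ℤ otherwise. A prime is *good* if it is not invertible in ℤ_X.

**Theorem A.** *Let X be a quasi-projective spherical G-variety over ℂ. There is a flat quasi-projective G-scheme 𝒳 over ℤ_X, with 𝒳_ℂ ≅ X, having the following properties.*

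1. *Every geometric fibre is spherical, with the same weight lattice, valuation cone, colours and coloured fan as X. Corresponding colours define the same functional on Λ and are moved by the same simple roots.*
2. *If X is projective, so is 𝒳. If X is affine, so is 𝒳, and its coordinate ring has a good filtration.*
3. *If X is smooth, so is 𝒳. If X is homogeneous, then 𝒳 = G/ℋ for a flat subgroup scheme ℋ. If X is wonderful, the boundary of 𝒳 is a relative simple normal crossings divisor and all geometric fibres are wonderful.*

**Theorem B.** *Suppose X has a spherical root of type N. Then no flat G-scheme of finite type over a discrete valuation ring of mixed characteristic (0,2) has geometric generic fibre X and a spherical geometric special fibre with the same weight lattice and valuation cone.*

**Corollary C.** *In every good characteristic, the fibres of 𝒳 are Frobenius split. They are strongly F-regular if X is affine, and globally F-regular if X is projective.*

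Suppose X is smooth and affine with connected generic B-stabilizers. Then Λ is saturated in the character lattice, so there is no root of type N. Hence X and T\*X have smooth affine models over ℤ. This supplies integral forms for the untwisted polarized hyperspherical varieties of [BZSV]. We do not treat the other hyperspherical varieties.

**Method.** Borovoi and Gagliardi [BG] descend spherical varieties between fields of characteristic 0. They rigidify an affine spherical variety by its U-invariants, observe that the rigidified objects form a torus orbit whose closure in the Alexeev–Brion moduli scheme [AB] is an affine space, and find a rational point on that orbit.

We use the same rigidification to find an integral point. Its coordinates are fixed one at a time, using the degenerations that lie on the coordinate axes. To prove that this point has good reduction, we show that rigidified p-adic models are parametrized by a polyhedron, and we compute that polyhedron.

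## 2. Notation and quoted results

Consider a spherical variety over an algebraically closed field of characteristic exponent p. Write Λ for its weight lattice, N = Hom(Λ,ℚ), and 𝒱 ⊂ N for its valuation cone. A B-stable prime divisor D defines ρ_D ∈ Hom(Λ,ℤ). The set Σ of spherical roots consists of the outer normals to the facets of 𝒱 that are primitive in Λ[1/p] ∩ ℤS.

**(F1)** [K1]. The cone 𝒱 contains the image of the antidominant chamber. It equals N exactly when the generic stabilizer contains a maximal unipotent subgroup. For an equivariant torus torsor over a spherical homogeneous space, colours correspond bijectively and the valuation cone is the preimage of that of the base.

For an affine variety with weight monoid Γ, the dual cone Γ^∨ is spanned by the ρ_D. The orbits correspond to the faces C of Γ^∨ whose relative interior meets 𝒱. The colours of such a face are those with ρ_D ∈ C.

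**(F2)** [K3, §§2, 5]. Each α ∈ S has one of four types. The relations hold on Λ, and q, q′ are powers of p.

| type | colours moved | relations |
|---|---|---|
| (p) | none | α^∨ = 0 |
| (b) | D | qρ_D = α^∨ |
| (a) | D, D′ | qρ_D + q′ρ_{D′} = α^∨, qρ_D(α) = q′ρ_{D′}(α) = 1, α ∈ Λ[1/p] |
| (2a) | D | 2qρ_D = α^∨ |

The type is (a) or (2a) exactly when a multiple of α lies in Σ. In characteristic 0 these cases are α ∈ Σ and 2α ∈ Σ respectively. For affine varieties, type (p) is equivalent to α^∨|_Λ = 0. Roots moving a common colour have the same type. Distinct roots α, α′ of type (b) move the same colour exactly when they are orthogonal and some qα + q′α′ lies in Σ.

Call simple roots of type (p) *black* and the others *white*. Spherical roots are orthogonal to black roots. Hence **a black root adjacent to the support of a spherical root belongs to that support**.

**(F3)** [Ak], [K2], [K3, §6]. In characteristic 0, each spherical root appears in this table, in Bourbaki numbering, or is twice an entry marked †. The doubles are the roots of type N.

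| support | root | white vertices |
|---|---|---|
| A₁ | α₁ | α₁ † |
| A₁×A₁ | α+α′ | both |
| Aₙ, n≥2 | α₁+…+αₙ | α₁, αₙ |
| Bₙ, n≥2 | α₁+…+αₙ | α₁ † |
| Bₙ, n≥2 | α₁+…+αₙ | α₁, αₙ |
| B₃ | α₁+2α₂+3α₃ | α₃ |
| Cₙ, n≥3 | α₁+2α₂+…+2αₙ₋₁+αₙ | α₂, and possibly α₁ |
| Dₙ, n≥3 | 2α₁+…+2αₙ₋₂+αₙ₋₁+αₙ | α₁ |
| F₄ | α₁+2α₂+3α₃+2α₄ | α₄ |
| G₂ | 2α₁+α₂ | α₁ † |
| G₂ | α₁+α₂ | both |

In positive characteristic one adds the transforms under inseparable isogenies. A support still has at most two white vertices, and roots with two are never doubled. The additional roots with two white vertices are:

- α+qα′ on A₁×A₁;
- for p = 2, the root 2ε₁ on Cₙ, with α₁, αₙ white;
- for p = 2, the root ε₁+ε₂ on Bₙ, with α₁, α₂ white;
- for p = 3, the root 3α₁+α₂ on G₂.

**(F4)** In characteristic 0, the set Σ is linearly independent, and (σ,σ′) ≤ 0 for σ ≠ σ′ [B1]. For affine X write ℂ[X] = ⊕_{λ∈Γ} V_λ. A *tail* is a weight λ+μ−ν with V_ν ⊂ V_λV_μ. The tails span the cone ℚ_{≥0}Σ and generate a free monoid [ACF].

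**(F5)** [FK]. Let A → A′ be a surjection of commutative G-algebras over ℤ, with pA′ = 0. Every U-invariant of A′ has a p^n-th power, for some n, that lifts to A^U. This follows from power reductivity, the identity A^U = (A⊗ℤ[G/U])^G, and [FK, Prop. 41].

**(F6)** [Gr]. Let H⁰(λ) be the dual Weyl module. Over ℤ it is the largest G-lattice in V_λ with a given highest weight space. A finite-dimensional G-module M over a field satisfies

dim M ≤ Σ_λ dim M^U_λ · dim H⁰(λ).

For a finitely generated saturated monoid Γ of dominant weights, the ℤ-algebra ∇_Γ = ⊕_{λ∈Γ} H⁰(λ) is finitely generated, with normal integral geometric fibres.

## 3. A saturation lemma

**Lemma 3.1.** *Let Σ₀ consist of the primitive vectors of ℤS on the rays of the spherical roots of X. Then ℤΣ₀ = ℤS ∩ ℚΣ.*

*Proof.* We show that Σ₀ is linearly independent modulo every prime p. Suppose a relation involves exactly the nonempty subset Σ′ ⊂ Σ₀. Let J be a connected component of the union of the supports of Σ′. No vertex of J can occur in just one member of Σ′ with coefficient 1.

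Let α be an end vertex of J that is long in J; in the simply laced case all vertices count as long. If J has a black branch vertex, let Θ be the black component containing it.

*Claim: Θ exists, and α lies in Θ or is adjacent to it.*

Suppose first that α is isolated in the support of some σ ∈ Σ′, so that σ = α or α+α′. By the table, any other σ′ ∈ Σ′ containing α has ⟨σ′,α^∨⟩ > 0. In the second case α^∨ = α′^∨ on Λ. In both cases (σ,σ′) > 0, contradicting (F4). So α occurs only in σ, with coefficient 1, which is impossible.

If α lies in a support of type Dₙ with n ≥ 4, the claim holds. Otherwise every support containing α is a path starting at α, in which α has coefficient 1. Write w for white, b for black and x for either, and use arrows for multiple edges. Read from α, the path is one of

w b…b w;  w b…b ⇒ x;  b w b;  b b ⇒ w;  b b ⇒ b w;  b ⇒ b…b w x;  x ⇛ w,

where the strings b…b may be empty. No pattern is an initial segment of another, and the coloured path determines the root.

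At least two such paths occur, so they diverge at a branch vertex interior to both. The pattern b w b is then excluded, because the third neighbour of the branch vertex would be black and outside the support. So the pattern is w b…b w, and the claim follows.

Thus J has type D or E, and consists of Θ and at most three white end vertices adjacent to Θ. Every member of Σ′ meeting J contains Θ. It has type A, with two of the white vertices, or type Dₙ with n ≥ 4, with one of them.

Suppose type A occurs. Then Θ is a path, and white vertices attached to its ends lie in no support of type D. Each white vertex of a root of type A must therefore lie in a second root of type A. This forces Θ = {β}, with the three roots αᵢ+β+αⱼ of D₄. These are independent modulo every prime.

Suppose only type D occurs. Each white vertex then occurs once, with coefficient 2, so p = 2. Modulo 2, each root is the sum of the two ends of its fork. There are at most two roots, since three would produce the affine diagram of E₆, and their forks differ. So they are independent modulo 2. ∎

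## 4. Models over a valuation ring

In §§4–7, X is affine with weight monoid Γ and open orbit X°. By [BG, §5], it has a ℚ-form R = ⊕_{λ∈Γ} V_λ. A *rigidification* is a choice of B-eigenfunctions f_λ, for λ ∈ Λ, with f_λf_μ = f_{λ+μ}. Fix one.

Write μ ≼ λ if λ−μ ∈ ℤS ∩ ℚ_{≥0}Σ, and put R_{≼λ} = ⊕_{μ≼λ} V_μ. For u ∈ 𝒱, let gr_u R be the graded algebra of the valuation u. Its multiplication retains the components V_λ⊗V_μ → V_ν with u(λ+μ−ν) = 0. It is spherical, with weight monoid Γ and spherical roots Σ ∩ u^⊥.

Let (K,v) be a complete discretely valued field of characteristic 0, with integers O, uniformizer π and algebraically closed residue field k of characteristic p. Normalize v(p) = 1. We replace K by finite extensions when needed.

An *invariant valuation* is a G(O)-invariant ℚ-valued valuation w of R_K extending v. It defines ξ_w ∈ N by ξ_w(λ) = w(f_λ). The sets {w ≥ a} are G_O-submodules, because G(O) → G(k) is onto.

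**Lemma 4.1.** *An invariant valuation w is determined by ξ_w.*

*Proof.* Suppose ξ_w = ξ_{w′} and w(f) > w′(f). Replacing f by a multiple of a power, assume w′(f) = 0. Let M be the G_O-module generated by f. Map the graded algebra ⊕ Mⁿtⁿ to D[t], where D is the domain {w′≥0}/{w′>0}.

The image contains a B-eigenvector of degree 1. By (F5), a power of it lifts to a B-eigenvector h ∈ Mⁿ with n > 0. Then w′(h) = 0 < w(h). This is impossible, since h is a multiple of some f_λ. ∎

A *model* is a ring A = {w ≥ 0}, where w is an invariant valuation with values in v(K^×). We write A = A_ξ, with ξ = ξ_w. The ring Ā = A⊗k is a domain, and its fraction field is the residue field of w.

By (F5), a p-power of any B-eigenvector of Ā is the reduction of a multiple of some f_λ. So Ā^U is multiplicity free, and Frac Ā is the function field of a spherical variety whose weight lattice spans ℚΛ. Let 𝒱_ξ ⊂ N be its valuation cone. This use of (F5) follows [KR] and [K2].

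Call A *exact* if all weights of Ā^U lie in Γ.

**Lemma 4.2.** *If p is good, every model is exact.*

*Proof.* The torus with character group Λ/(Λ∩ℚΣ) acts on R by G-automorphisms, acting on V_λ through λ. Its O-points preserve ξ, hence preserve A. So A is graded by this character group.

A B-eigenvector of Ā is homogeneous, by multiplicity one. Let μ be its weight, and lift it to a homogeneous T-eigenvector of A. The lift has a nonzero component in some V_λ, so μ−λ ∈ ℤS. By (F5), there is a power q of p with qμ ∈ Γ. Comparing degrees gives q(μ−λ) ∈ Λ ∩ ℚΣ.

By Lemma 3.1, μ−λ ∈ ℤΣ₀. Since p is good, Λ ∩ ℤΣ₀ has index prime to p in ℤΣ₀. Hence μ ∈ Λ, and so μ ∈ Γ because Γ is saturated. ∎

**Lemma 4.3.** *Let A = A_ξ be exact, and rescale the f_λ to have valuation 0. Then A has an O-basis of T-eigenvectors b_{λ,i} ∈ R_{≼λ}⊗K whose V_λ-components form a prescribed weight basis of H⁰(λ)_ℤ.*

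*Proof.* Put A_{≼λ} = A ∩ (R_{≼λ}⊗K) and M = A_{≼λ}⊗k ⊂ Ā. Let μ be a weight of M^U. Then μ ∈ Γ ∩ (λ+ℤS). Applying (F5) to ⊕ₙ A_{≼nλ} gives qμ ≼ qλ for some q. Hence μ ≼ λ.

The λ-weight space of A_{≼λ} is Of_λ, so projection maps A_{≼λ} into H⁰(λ)_O. By (F6), the kernel of M → H⁰(λ)_k has dimension at most

Σ_{μ≺λ} dim V_μ = dim M − dim V_λ.

So this map is onto, and by Nakayama's lemma A_{≼λ} → H⁰(λ)_O is onto. Choose lifts b_{λ,i}. They form a K-basis of R_K.

Expand an element of A in this basis, and take λ maximal for dominance among the indices that occur. The same highest weight argument places its V_λ-component in H⁰(λ)_O. Subtracting the corresponding terms and continuing shows that all coefficients lie in O. ∎

We call this a *standard basis*. It has four consequences.

**(E1)** Filtering A by the height ⟨λ,2ρ^∨⟩ gives gr A = ∇_Γ⊗O. So A is finitely generated and has a good filtration, and Spec Ā is normal and spherical with weight monoid Γ.

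**(E2)** For u ∈ 𝒱, the leading terms of the b_{λ,i} form a basis of gr_u A. The height filtration again gives ∇_Γ⊗O. So gr_u A is an exact model of gr_u R, with the same ξ.

**(E3)** For u ∈ 𝒱, the elements π^{−u(λ)/v(π)} b_{λ,i} span a G_O-algebra with special fibre gr_u A⊗k. So A_{ξ+u} exists, is exact, and has this special fibre.

**(E4)** The ideal of an orbit closure is I_u = ⊕_{u(λ)>0} V_λ⊗K for some u ∈ 𝒱 ∩ Γ^∨. The quotient A/(A∩I_u) is the degree 0 part of gr_u A. Its special fibre is therefore nonempty and integral, and f_λ vanishes there exactly when u(λ) > 0.

Let 𝒫 = 𝒫(R) ⊂ N be the set of ξ for which A_ξ exists over some finite extension of K.

**Proposition 4.4.** *For every prime p:*

1. *𝒫 is a convex rational polyhedron, and its tangent cone at ξ is 𝒱_ξ;*
2. *𝒫 + Σ^⊥ = 𝒫;*
3. *𝒫(gr_u R) ⊂ 𝒫(R) + ℚu for every u ∈ 𝒱.*

*Proof.* Let F be an algebraically closed valued field of characteristic (0,p), with value group Ω, and let x ∈ X°(F). Define w_x(f) to be the Gauss valuation of the function g ↦ f(gx), taken with respect to ℤ[G]. This is a mixed characteristic version of spherical tropicalization [TV].

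Let Δ_λ be the G_ℤ-module generated by f_λ. Then

trop(x)(λ) := w_x(f_λ) = min { v(h(x)) : h ∈ Δ_λ }  for λ ∈ Γ.

By quantifier elimination for algebraically closed valued fields [HHM, §2.1], the image of trop in Hom(Λ,Ω) is defined by a Boolean combination of rational affine inequalities that does not depend on F. Call this set 𝒫′(Ω). Taking x to be the generic point gives the following test.

(∗) Let ν be a valuation of R with values in an ordered ℚ-vector space Ω, extending the p-adic valuation. If ν ≥ ν(f_λ) on Δ_λ for all λ ∈ Γ, then λ ↦ ν(f_λ) lies in 𝒫′(Ω).

By (∗), 𝒫 ⊂ 𝒫′(ℚ). The valuations w_x, for x algebraic over K, give the reverse inclusion. We now use Ω = ℚ+ℚε, with ε a positive infinitesimal. Then ξ+εu ∈ 𝒫′(Ω) means that ξ+tu ∈ 𝒫 for all small rational t > 0.

Suppose ξ+εu = trop(x), with F ⊃ K. The first component of w_x is an invariant valuation with parameter ξ, so ξ ∈ 𝒫 by (∗). This proves that 𝒫 is closed. By Lemma 4.1, that component is the valuation of A_ξ. The second component then induces a G(k)-invariant valuation of Ā_ξ with parameter u. So u ∈ 𝒱_ξ.

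Conversely, let u ∈ 𝒱_ξ. Compose the valuation of A_ξ with u and apply (∗). This gives ξ+εu ∈ 𝒫′(Ω). So the tangent cone at ξ is 𝒱_ξ.

The real set defined by the same inequalities is therefore closed and locally convex. All its tangent cones contain the image of the antidominant chamber, so it is stable under translation by this full-dimensional cone. Hence it is connected. By the Tietze–Nakajima theorem, a closed connected locally convex subset of ℝⁿ is convex. This proves (1).

Part (2) follows by applying the K-points of the torus in Lemma 4.2.

For (3), let w₀ define a model of gr_u R with parameter ξ. Apply (∗) to the lexicographically ordered valuation f ↦ (u(f), w₀(gr f)). It gives ξ+tu ∈ 𝒫(R) for t ≫ 0. ∎

## 5. Choosing the rational form

**Lemma 5.1.** *Suppose Σ = {σ}. Then X has a rigidified ℚ-form such that, for every p,*

𝒫 = {ξ : ξ(σ) ≤ 0}

*and A₀ is obtained by base change from a subring of R defined over ℤ. If σ has type N and p = 2, then A₀ is not exact.*

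*Proof.* Write X° = G/H. The diagonalizable group with character group Λ/ℤσ acts on X°. The quotient G/H₁ has weight lattice ℤσ, and H is an intersection of kernels of characters of H₁.

By the rank one classification ([Ak]; see [K2, §§2–3]), H₁ is the preimage in a parabolic P⁻ of a subgroup H₀ of an adjoint quotient of P⁻. There are two cases.

- **(I)** H₀ contains the maximal torus. It is connected unless σ has type N. In type N, it is generated by its identity component and a lift n ∈ G(ℤ) of a reflection s_β. That component is then T ⊂ PGL₂, SO₂ₘ ⊂ SO₂ₘ₊₁ or SL₃ ⊂ G₂.
- **(II)** H₀ is SO₂ₘ₋₁ ⊂ PSO₂ₘ with m ≥ 2, or G₂ ⊂ SO₇. The homogeneous space is ℙ(W)∖{Q=0}, where W is the vector or spin representation with its split quadratic form Q. As base point take the sum y₀ of a highest and a lowest weight vector of W_ℤ, with Q(y₀) = 1.

These descriptions define H₁ over ℚ. A character χ of H₁ is determined by its restriction to T ∩ H₁ and, in type N, by χ(n). In that case χ|_T is s_β-invariant, so χ(n)² = χ(β^∨(−1)) = 1. Thus all characters of H₁ are defined over ℚ, and so is H.

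We obtain a form R ⊂ ℚ[G] with a base point x ∈ X°(ℚ). Scale the f_λ to have Gauss valuation 0 at all primes. Then trop(x) = 0 and A₀ = (R∩ℤ[G])⊗O. By Proposition 4.4, 𝒫 = {ξ(σ) ≤ c} with 0 ≤ c ≤ ∞. We show that c = 0.

In case (I), suppose c > 0. Then 𝒱₀ = N, so Frac Ā₀ ⊂ k(G) is right invariant under a maximal unipotent subgroup. The reduction of f_σ is also right T-invariant. These two subgroups generate a parabolic subgroup. But a flag variety has no B-eigenfunction of nonzero weight, a contradiction.

In case (II), f_σ is a multiple of the function induced by ℓ²/Q, where ℓ is the highest weight coordinate on W. Since G/P⁻ is proper, any point of G/H₁ can be moved by G(O) to a point [y] ∈ ℙ(W), with y primitive. The module W⊗k is simple, so g ↦ ℓ(gy) has Gauss valuation 0. The valuation of ℓ²/Q attached to [y] is therefore −v(Q(y)) ≤ 0, with equality at y₀. So c = 0.

Finally, let σ have type N and let p = 2. Then H₁ has a smooth model ℋ₁ = ℋ′ ⊔ nℋ′. On the generic fibre of G/ℋ′ there is a B-eigenfunction of weight σ/2, on which n acts by −1. Scale it to have Gauss valuation 0. Its reduction is n-invariant, so it lies in k(G/ℋ₁), which is contained in the residue field of w_x. Since σ/2 ∉ Λ, the model A₀ is not exact. ∎

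Return to a general affine X. For σ ∈ Σ, choose u_σ ∈ 𝒱 vanishing on σ and negative on the other spherical roots. Put R_σ = gr_{u_σ} R. Call a rigidified form *normalized* if every R_σ is as in Lemma 5.1.

**Lemma 5.2.** *X has a normalized form.*

*Proof.* By (F4), the monoid generated by the tails has a basis (σ̃)_{σ∈Σ}, where σ̃ is a multiple of σ and is itself a tail. Given t ∈ Hom(⊕ℤσ̃, ℚ^×), multiply each component V_λ⊗V_μ → V_ν of the product by t(λ+μ−ν). This is the torus action of [AB] and [BG]. It produces another form of X, and its effect on R_σ depends only on t(σ̃).

The algebra R_σ and the form given by Lemma 5.1 are two multiplication laws on ⊕V_λ that are isomorphic over ℂ. An isomorphism acts on the V_λ by a character s of Λ. So the two laws differ by the factors s(λ+μ−ν). Since σ̃ is a tail, s(σ̃) is rational. Choosing t(σ̃) accordingly for each σ matches all the R_σ at once. ∎

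## 6. The polyhedron

In §§6–7, X is also factorial, R is normalized and p is good. Factoriality means that the ρ_D, for all B-stable prime divisors D, form part of a basis of Hom(Λ,ℤ).

**Proposition 6.1.** *We have 𝒫 = 𝒱. In particular, 𝒱₀ = 𝒱.*

*Proof.* All models are exact, so 𝒫+𝒱 ⊂ 𝒫 by (E3). Take ξ in the relative interior of a facet of 𝒫, and put Y = Spec Ā_ξ. Then Y has weight monoid Γ and a single spherical root τ ∈ ℚ_{≥0}Σ. Its black roots are those of X.

We claim that τ is proportional to an element of Σ. Suppose not. The roots of X occurring in τ are supported in I = supp τ and are orthogonal to its black vertices. By (F3), I has exactly two white vertices and τ = aσ+a′σ′ with a, a′ > 0.

We first show that

(†) ρ_D(τ) ≤ 0 for every colour D of X of type (a).

Indeed, ρ_D spans an extremal ray of Γ^∨, so it is a positive multiple of ρ_E for a B-stable prime divisor E of Y. All colours of Y have type (b), so their functionals are proportional to simple coroots. By (F2) and factoriality, ρ_D is not proportional to a simple coroot. Hence E is G-stable, and ρ_E(τ) ≤ 0.

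We now go through the possibilities for τ in (F3).

*Case 1: I = {α,α′} has type A₁×A₁.* By (F2) for Y, the coroots α^∨ and α′^∨ are proportional on Λ, with positive ratio. But α ∈ ℚσ+ℚσ′ ⊂ ℚΛ, a contradiction.

*Case 2: I is connected of rank 2.* Up to scalars, σ and σ′ are among α₁, α₂ and α₁+α₂. We claim that one of them is a multiple of a simple root α with ⟨τ,α^∨⟩ > 0.

This is clear if both are multiples of simple roots. Otherwise (F4) forces the pair {α₁+α₂, α}, with α short in B₂ or G₂. Then τ is α₁+2α₂ or 3α₁+α₂, and the claim again holds.

By (†), α cannot have type (a). So it has type (2a), p is odd, and α^∨ is even on Λ. But for odd p the list gives ⟨τ,α^∨⟩ ∈ {1,3}. This contradicts τ ∈ Λ[1/p].

*Case 3: I has rank n ≥ 3, with α₁ and αₙ white.* A root of X supported in I and containing both white vertices has support I, and by the table it equals τ. So one of σ, σ′ has support Aₙ₋₁, with α₁ as its only white vertex. No such root is in the table.

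*Case 4: I has type Bₙ or Cₙ with n ≥ 3, and α₁, α₂ are white.* Here τ = ε₁+ε₂. As in Case 3, each of σ, σ′ contains one white vertex. So σ is a multiple of α₁ and σ′ is a multiple of ε₂. The table excludes Cₙ.

Hence I has type Bₙ and p = 2. As p is good, σ = α₁, σ′ = α₂+…+αₙ and τ = σ+2σ′. On τ, the two colours moved by α₁ take the odd values 1+2ρ_D(σ′). Their sum is ⟨τ,α₁^∨⟩ = 0. So one value is positive, contradicting (†).

This proves the claim. Thus 𝒫 is defined by inequalities ξ(σ) ≤ c_σ, with c_σ ∈ ℚ ∪ {∞}. By (E2), 𝒫 ⊂ 𝒫(R_σ), so c_σ ≤ 0. By Proposition 4.4(3), c_σ ≥ 0. ∎

## 7. Descent

So far, A₀ is defined over a possibly wildly ramified extension. To descend it we control its infinitesimal automorphisms.

**Lemma 7.1.** *Let γ ∈ ℤS ∩ ℚ_{≥0}Σ be nonzero. If ∇_Γ⊗k has a nonzero G-equivariant derivation of degree −γ, then γ is proportional to a spherical root.*

*Proof.* Necessarily γ ∈ Λ. Let P⁻ be the opposite parabolic whose Levi subgroup has the black roots as simple roots. Let H_Λ ⊂ P⁻ be the common kernel of the characters in Λ. The fraction field of ∇_Γ⊗k is k(G/H_Λ).

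The derivation is therefore an H_Λ-invariant vector of weight γ in 𝔤/Lie H_Λ. So γ is a positive root, and e_γ is U⁻-invariant in 𝔤/𝔭⁻.

Choose α ∈ S with ⟨γ,α^∨⟩ > 0; it is white. Suppose γ ≠ α, and let r be maximal such that γ+rα is a root. The j-th divided power of e_{−α} sends e_γ to ±binom(r+j, j) e_{γ−jα}. Either r = 0, or we are in G₂ with r = 1, where j = 1, 2 give the coefficients 2, 3. In every characteristic some coefficient is nonzero. So some positive root γ−jα is a root of P⁻.

In all cases, α is the only white vertex of supp γ. The vectors supported there and orthogonal to the black vertices form a line. This line contains γ and every spherical root occurring in γ. ∎

**Proposition 7.2.** *There is a G-stable ℤ_X-subalgebra 𝒜 ⊂ R, with a standard basis over ℤ_X, such that 𝒜⊗O = A₀ at every good prime.*

*Proof.* Fix p. Choose a finite Galois extension L/ℚ_p and x ∈ X°(L) with trop(x) = 0. Put A = {f ∈ R_L : w_x(f) ≥ 0}. By faithful flatness and Lemmas 4.1 and 4.3, A is Galois stable and has a standard basis b.

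Let C = O_L⊗_{ℤ_p}O_L. The two embeddings of L in L⊗L give bases b¹, b² of R⊗L⊗L. By faithfully flat descent, A descends to ℤ_p if their transition matrix m has entries in C. We know three things about m.

- It is unitriangular for ≼.
- Its entries lie in ∏_{Gal(L/ℚ_p)} O_L, because A is Galois stable.
- Its entries with shift λ−μ on a ray ℚσ lie in C. These entries form the transition matrix for gr_{u_σ}A, which is defined over ℤ by (E2) and Lemmas 4.1 and 5.1.

Let C′ be the finite C-algebra generated by the entries of m, and put C″ = C′⊗_C C′. Over C′, the matrix m defines an isomorphism between the two pullbacks of A. Pull this isomorphism back along the two maps C′ → C″. The two results differ by a G-algebra automorphism ψ of A⊗C″.

The automorphism ψ is unitriangular. Each ray of Σ is a face of ℚ_{≥0}Σ, so the entries of ψ−1 with shift on such a ray vanish.

Suppose ψ ≠ 1, and choose a shift γ of minimal height occurring in ψ−1. Use the identity

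(ψ−1)(ab) = (ψ−1)(a)·b + a·(ψ−1)(b) + (ψ−1)(a)·(ψ−1)(b).

It shows that the entries of shift γ define a nonzero G-equivariant derivation ∇_Γ → ∇_Γ⊗C″ of degree −γ.

The ℤ_p-module C″ is finitely generated. Take n maximal such that these entries all lie in pⁿC″, and apply a suitable linear form pⁿC″/pⁿ⁺¹C″ → 𝔽_p. This gives a nonzero derivation of ∇_Γ⊗𝔽_p of degree −γ. By Lemma 7.1, γ lies on a ray of Σ, a contradiction.

So ψ = 1, and the two maps C′ → C″ agree. Thus C → C′ is a finite epimorphism of rings, hence surjective. Therefore A descends to a ℤ_p-algebra A_p.

The lattice A_p ∩ (R_{≼λ}⊗ℚ_p) contains ⊕_{μ≼λ} Δ_μ⊗ℤ_p. Equality holds for almost all p, since Δ_μ has finite index in H⁰(μ)_ℤ. So these local lattices come from a unique ℤ_X-lattice. The ring 𝒜 of elements of R lying in A_p for all good p has the required properties. ∎

## 8. Proof of Theorem A, parts 1 and 2

**The factorial affine case.** Put 𝒳 = Spec 𝒜, and let Y be a geometric fibre in characteristic p. It has weight monoid Γ and valuation cone 𝒱. By (F1), it remains to compare colours. Every colour E of Y has ρ_E ∈ ⊕ ℕρ_D.

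By (F2), X and Y have the same roots of types (p) and (b). If α has type (a) for X, then α^∨ = ρ_D+ρ_{D′} is not divisible by 2, so α has type (a) for Y. If α has type (2a) for X, then p is odd and α ∉ Λ[1/p], so α has type (2a) for Y.

The relations in (F2) now force all q to equal 1. They also show that the colours moved by a given α have the same functionals in X and Y.

It remains to show that ρ_E = ρ_{E′} = ρ_D implies E = E′. Let α and α′ move E and E′ respectively; both move D. In type (2a), α = α′. In type (b), either α = α′ or α+α′ ∈ Σ, and (F2) gives E = E′.

In type (a), let D′ be the other colour moved by α. Let s, s′ be the reductions of eigenfunctions f_λ with divisors D, D′. Both weights pair to 1 with α^∨. Hence

h = (e_{−α}s)/s − (e_{−α}s′)/s′

is U-invariant of weight −α. It has a pole along E, because α moves E and only s vanishes there. So h ≠ 0, and its order along E′ is −ρ_D(α) = −1. If α did not move E′, neither term would have a pole along E′. So α moves E′, and E′ = E.

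**The affine case.** We use the Cox ring construction ([B2]; compare [BG, §6]). Pass to a finite central cover of G that is the product of a torus and a simply connected group. Put

R̃ = ⊕_{n∈ℤ^𝔅} H⁰(X, 𝒪(Σ n_D D)),

where 𝔅 is the set of B-stable prime divisors. Then Spec R̃ is a factorial affine spherical variety for G × 𝔾_m^𝔅, with the same spherical roots as X.

Let 𝒜 be the degree 0 part of its integral model. It inherits a standard basis. The kernel of the cover acts trivially on it, by flatness.

Since X is affine, every degree occurs in R̃, and hence in each fibre of its model. So, in each fibre, the torus acts freely on the open orbit, and its field of invariants is the fraction field of the degree 0 part. By (F1), the fibres of Spec 𝒜 have the valuation cone, colours and coloured fan of X. By Proposition 4.4 and (E3), we again have 𝒫 = 𝒱.

**The quasi-projective case.** Embed X equivariantly as an open subset of a normal projective variety, with a very ample G-linearized line bundle. Its section ring is spherical for G × 𝔾_m and has the same spherical roots. Apply the affine case and take Proj.

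By (E4), each orbit closure extends to a flat closed subscheme whose fibres are the corresponding orbit closures. Removing those that lie outside X gives 𝒳. ∎

## 9. Smoothness

**Lemma 9.1.** *Let X be smooth and affine, with a rigidified form for which 𝒫 = 𝒱 and A₀ is exact. Then A₀ is smooth over O.*

*Proof.* By (E4) and (F1), the closure of the closed orbit has reduced homogeneous fibres. It is therefore smooth, has an O-point, and equals G/ℋ with ℋ flat [We].

By Luna's slice theorem, after extending K we have X_K = G ×^{ℋ_K} W for a representation W. An ℋ-stable lattice in W defines a vector bundle over G/ℋ. Its coordinate ring is a smooth model, hence equals A_u for some u ∈ 𝒱.

By (E3), gr_u A₀ has smooth special fibre. By (E4), every orbit closure of its generic fibre specializes to that fibre. So gr_u R is smooth. Smooth affine spherical varieties in characteristic 0 are determined by their weight monoids [Lo]. Hence gr_u R has the same spherical roots as R, which means u ∈ Σ^⊥. So gr_u A₀ = A₀, and A₀ is smooth. ∎

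**Lemma 9.2.** *Let 𝒜 be an affine model from §8. Let f = f_λ with λ ∈ Γ, and let P = M⋉P_u be the stabilizer of the line through f. Then 𝒜_f is a polynomial ring over (𝒜^{P_u})_f, in variables with weights in ℤS.*

*Proof.* The scheme Spec (∇_Γ)_f maps equivariantly to the big cell P_u ⊂ G/P⁻. Therefore

(∇_Γ)_f = (∇_Γ^{P_u})_f ⊗ ℤ[P_u].

The basis vectors b_{μ,i} whose weights differ from μ by a sum of roots of M are P_u-invariant, for weight reasons. Hence gr(𝒜^{P_u}) = ∇_Γ^{P_u}⊗ℤ_X.

Lift the root coordinates of P_u to T-eigenvectors x_β ∈ 𝒜_f. The map from the polynomial ring (𝒜^{P_u})_f[x_β] to 𝒜_f is an isomorphism on associated graded rings. On each T-weight space the height filtration is exhaustive and bounded below. So the map is an isomorphism. ∎

*Proof of Theorem A, part 3.* Let X be smooth. Let R be the coordinate ring of X, or of the cone used in §8. Fix an orbit of X. Choose λ in the relative interior of the face of Γ formed by the μ for which f_μ does not vanish on that orbit. Put f = f_λ.

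Then Spec R_f meets only orbits whose closures contain the fixed orbit, so it is smooth. By Lemma 9.2, Z = Spec (R^{P_u})_f is a smooth affine spherical M-variety. Its tails are the tails of R supported on the simple roots of M. The ring (𝒜^{P_u})_f⊗O is an exact model of Z with parameter 0.

We check that 𝒫(Z) = 𝒱(Z). Let η be a dominant cocharacter with centralizer M. Lift a point z of the open orbit of Z to y ∈ Spec R_f. For v(t) ≫ 0, the minimum defining trop(η(t)y) is attained on the P_u-invariant part of each Δ_μ. Hence

trop(η(t)y) = trop_M(z) − v(t)η.

The left side lies in 𝒱, and η vanishes on the spherical roots of Z. So 𝒫(Z) ⊂ 𝒱(Z), and (E3) gives equality.

Lemmas 9.1 and 9.2 now show that 𝒜_f is smooth. In the cone case it contains a unit of degree 1, because the line bundle is globally generated, so its degree 0 part is smooth too. These charts meet every orbit of every fibre. Hence 𝒳 is smooth.

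If X is homogeneous, then (𝒜^{P_u})_f is a Laurent polynomial ring. So 𝒳 has a ℤ_X-point, and its stabilizer ℋ is flat, with 𝒳 = G/ℋ [We].

If X is wonderful, take the closed orbit. Then 𝒜^{P_u} = 𝒜^U. The chart is an affine space with coordinates x_β and f_{−σ}, where σ runs through the spherical roots normalized to be primitive in Λ. The boundary components are the hyperplanes f_{−σ} = 0. The translates of this chart cover every geometric fibre, which proves the last assertion. ∎

## 10. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Suppose such a scheme exists. Extend the base to a ring O as in §4. Pass to the smooth locus and remove the closure of X∖X°.

Choose an equivariant 𝔾_m-torsor over X° whose total space is quasi-affine. The torsor extends to the model, which is regular. The linearization also extends: its order c along the special fibre satisfies c = 2c, by the cocycle identity. The two fibres of the total space again have equal weight lattices and valuation cones.

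Replace X by the affine closure of this torsor, and take a normalized form R. The special fibre defines an invariant valuation, hence a model A_ξ. By hypothesis, A_ξ is exact and 𝒱_ξ = 𝒱. By convexity, 𝒫 ⊂ ξ+𝒱.

Let σ have type N. By Proposition 4.4(3), 𝒫 contains a multiple of u_σ, so ξ(σ) ≥ 0. By (E2), R_σ has an exact model with parameter ξ. Since −ξ lies in the valuation cone of R_σ, (E3) shows that its model with parameter 0 is exact. This contradicts Lemma 5.1. ∎

*Proof of Corollary C.* First let X be affine and factorial, with fibre Y. By §8 and (E4), each B-stable prime divisor of Y is the divisor of some f_λ. These divisors generate the class group, so Y is factorial.

The ring k[G/U] is strongly F-regular [Ha]. So is ∇_Γ⊗k, being a direct summand of k[G/U]⊗k[Γ]. F-rationality deforms, so the Rees algebra of the height filtration shows that k[Y] is F-rational, and in particular Cohen–Macaulay. Being factorial, it is Gorenstein. It is therefore strongly F-regular.

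The fibres in the general affine case have coordinate rings that are direct summands of such rings, so they are strongly F-regular. A projective variety with a strongly F-regular section ring is globally F-regular [Sm]. All these varieties, and their open subsets, are Frobenius split. ∎
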